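\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.45cm]{geometry}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{propn}[thm]{Proposition}
\newtheorem*{propn*}{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\qp}{\mathbb{Q}_p}
\newcommand{\qpb}{\overline{\mathbb{Q}}_p}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
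\newcommand{\cR}{\mathcal{R}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\ind}{\mathrm{Ind}}
\newcommand{\cind}{\textnormal{c-ind}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\Nm}{\mathrm{Nm}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\fil}{\mathrm{Fil}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\uss}{\mathrm{SS}}

\begin{document}

\title[Universal supersingular representations]{The universal supersingular mod-$p$ representations of $p$-adic $\GL_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be any prime, $F$ any finite extension of $\qp$, and $n\geq 3$. We prove that the universal supersingular representation of $\GL_n(F)$ attached to an arbitrary Serre weight is nonzero, non-admissible, and of infinite length. In particular, we answer a question of Abe--Henniart--Herzig--Vign\'eras for these groups. The proof exhibits supersingular Hecke eigenvalues in the first cohomology of parabolically induced representations.
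\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a finite extension of $\qp$ with ring of integers $\fo$, and put $G:=\GL_n(F)$ and $K:=\GL_n(\fo)$. By work of Barthel--Livn\'e, Herzig, and Abe--Henniart--Herzig--Vign\'eras (\cite{BL}, \cite{Her}, \cite{AHHV}), the irreducible admissible mod-$p$ representations of $G$ are built from supersingular ones. The latter are, up to twist, the irreducible admissible quotients of the \emph{universal supersingular representations}
$$\uss(\sigma):=\cind_K^G(\sigma)\big/(T_1,\ldots,T_{n-1},T_n-1).$$
Here $\sigma$ is a weight, that is, an irreducible smooth representation of $K$, and the $T_i$ are the standard Hecke operators.

For $\GL_2(\qp)$, Breuil showed that $\uss(\sigma)$ is irreducible and admissible (\cite{Bre}). For $n=2$ and $F\neq\qp$ it is not admissible (see \cite{Wu} and the references there). For $n\geq 3$ it has not even been known in general whether $\uss(\sigma)$ is nonzero; this is Question 12 of \cite{Q}. Nakayama's lemma does not apply, since $\cind_K^G(\sigma)$ is not finitely generated over its Hecke algebra. Freeness is known in special cases, by Bella\"iche--Otwinowska for the trivial weight of $\mathrm{PGL}_3$ (\cite{BO}) and by Gro\ss e-Kl\"onne for $F=\qp$ and weights in the bottom alcove (\cite{GK}). Global methods give nonvanishing for some weights (\cite{HKV}), and work on Serre weight conjectures gives access to generic weights when $F$ is unramified.

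The strongest result to date is due to Feng--Lee--Li--McDonald--Reddy (\cite{FLLMR}). They prove that $\uss(\sigma)$ is non-admissible and of infinite length if $F$ is unramified, $\sigma$ is sufficiently deep in its alcove (which forces $p$ to be large), and this alcove is ``special.'' For $F=\qp$, the proportion of special alcoves is $1/(n-1)$. The purpose of this article is to treat all $p$, all $F$, and all $\sigma$. Coefficients lie in an algebraically closed field $C$ of characteristic $p$.

\begin{thm*}[Theorem \ref{main}]
Let $n\geq 3$ and let $\sigma$ be any weight.
\begin{enumerate}[(a)]
\item The representation $\uss(\sigma)$ is nonzero. Moreover, $\sigma$ is contained in an irreducible admissible supersingular representation of $G$.
\item It has infinitely many pairwise non-isomorphic irreducible admissible subquotients.
\item It is not admissible.
\end{enumerate}
\end{thm*}

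It follows that $\cind_K^G(\sigma)$ has nonzero specialization at every system of Hecke eigenvalues (Corollary \ref{alleig}).

Our starting point is an idea of Kozio\l\ (\cite{Koz}). Using the Mackey formula and Shapiro's lemma, he computed the Hecke action on the first pro-$p$-Iwahori cohomology of a principal series, and found that it contains supersingular modules as soon as $n\geq 3$. We carry out a calculation of the same kind with coefficients in a weight, for the maximal parabolic subgroup $P=MN$ with $M=\GL_{n-1}(F)\times F^\times$. After the preliminaries of Sections \ref{notation} and \ref{hecke}, this is done in Section \ref{cohomology}.

\begin{propn*}[Proposition \ref{ss}]
Let $n\geq 3$ and let $\tau$ be an irreducible admissible supersingular representation of $M$. Then $T_1,\ldots,T_{n-1}$ act nilpotently on the target of the edge map
$$\Ext^1_K\big(\sigma,\ind_P^G(\tau)\big)\longrightarrow\Hom_{M\cap K}\big(\rH_1(N\cap K,\sigma),\tau\big).$$
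\end{propn*}

Related calculations with the Bruhat filtration appear in \cite{Hau}. A supersingular class in $\Ext^1_K(\sigma,\ind_P^G(\tau))$ is not enough to show $\uss(\sigma)\neq 0$, because it could come from a higher Tor group of $\cind_K^G(\sigma)$ over the Hecke algebra. It is enough if the class can be killed inside an \emph{admissible} representation (Proposition \ref{extensions}). Letting the central character of $\tau$ vary then gives parts (b) and (c).

Section \ref{global} supplies the admissible representations, as spaces of automorphic forms on definite unitary groups. We avoid Serre weight conjectures by using forms of very small positive slope, whose reductions are detected by a prescribed weight. The principle that small slopes control weights is familiar from \cite{BG}, and the passage from weight two to higher weight at constant slope is used in \cite{BP}. The weight two forms we need are constructed in Appendix \ref{app}, from abelian varieties and potential automorphy. The proof of the theorem is completed in Section \ref{conclusion}.

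Question 12 of \cite{Q} is posed for all reductive groups over all nonarchimedean local fields. We use automorphic induction and the assumption $\mathrm{char}(F)=0$, and make no claim beyond $\GL_n$ over $p$-adic fields.

\section{Notation and Preliminaries}\label{notation}

\subsection{Basic notation}
Let $\fp$, $\varpi$ and $k_F$ be the maximal ideal, a uniformizer and the residue field of $\fo$, and let $q:=|k_F|$ and $\Nm:=\mathrm{N}_{F/\qp}$. We normalize the valuation of $\qpb$ by $\val(\varpi)=1$, denote its residue field by $k$ and Teichm\"uller lifts by $[\,\cdot\,]$, and fix an isomorphism $\qpb\cong\mathbb{C}$. The letter $C$ denotes an algebraically closed field containing $k$. \textbf{We assume $n\geq 3$}, except in Corollary \ref{alleig}.

For a subgroup $H\subset G$ we write $H_0:=H\cap K$. Let $U$ be the upper triangular unipotent subgroup, $I\subset K$ the upper Iwahori subgroup, and $I_1$ its pro-$p$-Sylow subgroup. For dominant $\nu=(\nu_1\geq\cdots\geq\nu_n)\in\Z^n$, set
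$$t^\nu:=\diag(\varpi^{\nu_1},\ldots,\varpi^{\nu_n}),\qquad K_\nu:=K\cap t^\nu Kt^{-\nu}.$$
Let $P_\nu=M_\nu N_\nu$ be the upper parabolic subgroup whose Levi factor is the centralizer of $t^\nu$, and let $\overline{N}_\nu$ be opposite to $N_\nu$. When $\nu=\omega_i:=(1^i,0^{n-i})$ we write $t_i$ and $N_i$, and let $\cP_i\subset K$ be the preimage of $P_{\omega_i}(k_F)$.

Finally, $P=MN$ is the \emph{lower} parabolic subgroup of type $(n-1,1)$, that is, the stabilizer of the line spanned by the last basis vector $e_n$. Thus $N\cong F^{n-1}$, and $t_{n-1}$ is central in $M$.

\subsection{Smooth representations}
Representations and Ext groups are smooth unless we say otherwise. We write $[g,v]$ for the element $g\otimes v$ of a compact induction $\cind_H^G(W)=C[G]\otimes_{C[H]}W$. Since Iwasawa algebras of compact $p$-adic Lie groups are noetherian, admissible representations are artinian and their subquotients are admissible.

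\begin{lemma}\label{smooth}
Let $H$ be a $p$-adic Lie group. A $C[H]$-module which is an extension of two smooth representations is smooth.
\end{lemma}

\begin{proof}
Let $v$ be a vector, let $J$ be a uniform open subgroup fixing its image in the quotient, and let $g\in J$. As $(g-1)v$ is smooth, $(g^{p^s}-1)v=(g-1)^{p^s}v=0$ for large $s$. The map $x\mapsto g^{p^sx}v-v$ on $\Z_p$ takes values in smooth vectors fixed by $g^{p^s}$, hence by $g^{p^s\Z_p}$. It is therefore additive, and kills $p\Z_p$. Letting $g$ run through an ordered basis of $J$, we see that $v$ has open stabilizer.
\end{proof}

\begin{lemma}\label{finite}
Let $W$ be an admissible representation of $G$. Let $\mathcal{Z}(W)$ be the set of $z\in C^\times$ such that $\Ext^1_G(W,\ind_P^G(\tau))\neq 0$ for some smooth $M$-representation $\tau$ on which $t_{n-1}$ acts by $z$. Then $\mathcal{Z}(W)$ is finite.
\end{lemma}

\begin{proof}
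By \cite[Theorems A, B, C]{Hey}, there is a bounded complex $\mathrm{L}$ of smooth $M$-representations such that $\Ext^1_G(W,\ind_P^G(\tau))=\Hom_{D(M)}(\mathrm{L},\tau[1])$ for all $\tau$, and such that $\rH^*(J,\mathrm{L})$ is finite-dimensional for a torsion-free open pro-$p$ subgroup $J\subset M$. Suppose $z$ is not an eigenvalue of $t_{n-1}$ on $\rH^*(J,\mathrm{L})$. The cone of $t_{n-1}-z$ on $\mathrm{L}$ is then bounded with no $J$-cohomology, so it is zero. Thus the natural endomorphism $t_{n-1}-z$ is invertible on $\mathrm{L}$ and zero on $\tau[1]$, and $z\notin\mathcal{Z}(W)$.
\end{proof}

\section{Hecke algebras}\label{hecke}

\subsection{Definitions}
Let $\sigma$ be a weight. It is defined over $k$ and has a $q$-restricted highest weight $\lambda$. Put $\Sigma_\sigma:=\{j:\lambda_j=\lambda_{j+1}\}$. We call $\sigma$ \emph{regular} if $\Sigma_\sigma=\emptyset$, and \emph{$M$-regular} if $n-1\notin\Sigma_\sigma$. We have $\dim(\sigma)=1$ if and only if $\Sigma_\sigma=\{1,\ldots,n-1\}$.

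Set $X_\sigma:=\cind_K^G(\sigma)$. For dominant $\nu$, let $p_\nu$ be the projection $\sigma\to\sigma_{\overline{N}_{\nu,0}}\cong\sigma^{N_{\nu,0}}\subset\sigma$, and define $T_\nu\in\End_G(X_\sigma)$ by
\begin{equation}\label{Tnu}
T_\nu[1,v]:=\sum_{g\in K/K_\nu}[gt^\nu,p_\nu(g^{-1}v)].
\end{equation}
Put $T_i:=T_{\omega_i}$. By the mod-$p$ Satake isomorphism and its explicit inverse (\cite[Section 2.2 and Proposition 5.1]{Her}), we have
$$\End_G(X_\sigma)=\cH:=C[T_1,\ldots,T_{n-1},T_n^{\pm1}],$$
and
\begin{equation}\label{satake}
\prod_iT_i^{m_i}=\sum_\nu T_\nu,
\end{equation}
where $\nu$ runs over the dominant elements with $\sum_im_i\omega_i-\nu\in\sum_{j\in\Sigma_\sigma}\Z_{\geq0}(e_j-e_{j+1})$. We set $\fm:=(T_1,\ldots,T_{n-1},T_n-1)$, so that $\uss(\sigma)=X_\sigma/\fm X_\sigma$.

\subsection{Parabolic induction}\label{facts}
For $z\in C^\times$, let $x_z:\cH\to C$ be the character
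$$T_1,\ldots,T_{n-2}\longmapsto0,\qquad T_{n-1}\longmapsto z,\qquad T_n\longmapsto1.$$
We recall the following results. The references to \cite{Her} are for $C=k$; see \cite{AHHV} for general $C$.
\begin{enumerate}[(F1)]
\item The operator $T_{n-1}$ acts on $(X_\sigma)_N=\cind_{M_0}^M(\sigma_{N_0})$ as the central element $t_{n-1}$ (\cite[Section 2.3]{Her}).
\item Every weight $\sigma'$ of $M$ equals $\widetilde\sigma_{N_0}$ for an $M$-regular weight $\widetilde\sigma$ of $G$. We have $X_{\widetilde\sigma}\otimes_{\cH,x_z}C\cong\ind_P^G(V_z)$, where $V_z$ is a quotient of $\cind_{M_0}^M(\sigma')$ on which $t_{n-1}$ acts by $z$ and $t_n$ acts trivially (\cite[Lemma 2.5 and Theorem 3.1]{Her}).
\item An irreducible admissible quotient of $X_{\widetilde\sigma}\otimes_{\cH,x_z}C$ has the form $\ind_P^G(\tau)$ with $\tau$ irreducible, admissible and supersingular (\cite[Theorem 1.1 and Section 9]{Her}).
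\item The functor $\ind_P^G$ is exact and fully faithful (\cite{Vig}).
\item Let $\tau$ be an irreducible admissible supersingular representation of $M$. Let $t$ be a diagonal matrix with entries in $\varpi^{\Z}$ which is not central in $M$, and let $R\subset M$ be the unipotent radical which it contracts. Then $y\mapsto\sum_{u\in R_0/tR_0t^{-1}}uty$ is locally nilpotent on $\tau^{R_0}$. Indeed, this operator is locally finite by admissibility, and the ordinary parts of $\tau$ for proper parabolic subgroups vanish (\cite{Eme}, \cite{AHV}).
\item If two weights $\sigma_1,\sigma_2$ satisfy $\sigma_1^{I_1}\cong\sigma_2^{I_1}$ as characters of $I$, there are $\cH$-linear $G$-maps $X_{\sigma_1}\rightleftarrows X_{\sigma_2}$ whose composites are nonzero elements of $\cH$ (\cite[Section 6]{Her}).
\end{enumerate}

\subsection{Parahoric operators}
For $1\leq i\leq n-1$, let $Y_i:=\cind_{\cP_i}^G(\sigma^{N_{i,0}})$. It carries the endomorphism
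\begin{equation}\label{Ui}
U_i[1,v]:=\sum_{u\in N_{i,0}/t_iN_{i,0}t_i^{-1}}[ut_i,v].
\end{equation}
For a character $\chi$ of $I$, the same formula defines commuting endomorphisms $U_1,\ldots,U_n$ of $\cind_I^G(\chi)$. These act on the $(I,\chi)$-eigenvectors of any representation.

\begin{lemma}\label{factor}
If $\nu_i-\nu_{i+1}>m$, then $T_\nu$ factors as $X_\sigma\to Y_i\xrightarrow{U_i^m}Y_i\to X_\sigma$.
\end{lemma}

\begin{proof}
Let $\nu':=\nu-m\omega_i$. Since $\nu'_i>\nu'_{i+1}$, the right-hand side of \eqref{Tnu} for $\nu'$ makes sense in $Y_i$, and defines the first map. The last map is $[g,v]\mapsto[g,v]$. We have $p_\nu=p_{\nu'}$. The elements $t^{\nu'}ut^{-\nu'}$ with $u\in N_{i,0}/t_i^mN_{i,0}t_i^{-m}$ represent $K_{\nu'}/K_\nu$ and act trivially on $\sigma$. Hence the composite is $T_\nu$.
\end{proof}

\begin{lemma}\label{iwahori}
Let $C=k$, let $\sigma$ be a weight and put $\chi:=\sigma^{I_1}$. There is a nonzero $h\in\cH$ with the following property. Let $\cR$ be a commutative $k$-algebra, $\cB$ a smooth $\cR[G]$-module, and $\phi\in\cB$ an $(I,\chi)$-eigenvector with $U_i\phi=x_i\phi$, where $x_i\in\cR$ and $x_n\in\cR^\times$. Then there is $\mathsf{f}\in\Hom_K(\sigma,\cB)$ with $T_i\mathsf{f}=x_i\mathsf{f}$, whose annihilator in $\cR$ kills $h(x_1,\ldots,x_n)\phi$.
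\end{lemma}

\begin{proof}
Suppose first that $\sigma$ is regular, with highest weight vector $v^+$. Let $\mathsf{a}:\cind_I^G(\chi)\to X_\sigma$ be the surjection given by $v^+$. Let $\mathsf{b}:X_\sigma\to\cind_I^G(\chi)$ be given by the right-hand side of \eqref{Tnu} with $\nu=\omega_1+\cdots+\omega_{n-1}$.

By regularity, a permutation matrix $w$ satisfies $p_\nu(wv^+)\neq0$ only if $w\in M_\nu$. By the Bruhat decomposition, only the cosets contained in $U_0K_\nu$ contribute to \eqref{Tnu} when $v=v^+$. This gives $T_i\mathsf{a}=\mathsf{a}U_i$ and $\mathsf{b}\mathsf{a}=U_1\cdots U_{n-1}$, and hence also $\mathsf{b}T_i=U_i\mathsf{b}$. We take $\mathsf{f}:=\phi\circ\mathsf{b}$ and $h:=T_1\cdots T_{n-1}$.

In general, apply this to the regular weight with character $\chi$, compose with the map in (F6), and multiply $h$ by the element of $\cH$ appearing there.
\end{proof}

\section{Cohomology of parabolic inductions}\label{cohomology}

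\subsection{The edge map}
In this section, homology is that of abstract groups. For smooth representations $Y$ of $P$ and $\tau$ of $M$, put
$$\cC(Y,\tau):=\Hom_M\big(\rH_1(N,Y),\tau\big).$$
Suppose $Y$ is a representation of $G$. Frobenius reciprocity, Lemma \ref{smooth}, and the inflation-restriction sequence for $\Hom_C(Y,\tau)$ give an exact sequence
\begin{equation}\label{edge}
\Ext^1_G\big(Y,\ind_P^G(\tau)\big)=\Ext^1_{C[P]}(Y,\tau)\longrightarrow\cC(Y,\tau)\longrightarrow\Ext^2_{C[M]}(Y_N,\tau),
\end{equation}
natural in $Y$ and $\tau$.

\begin{lemma}\label{shapiro}
Let $P'=M'N'$ be a compact open subgroup of $P$, with $M'\subset M$ and $N'\subset N$, and let $W\neq0$ be a finite-dimensional smooth representation of $P'$. Then $\rH_1(N',W)$ is a nonzero finite-dimensional smooth representation of $M'$, and
$$\rH_1\big(N,\cind_{P'}^P(W)\big)=\cind_{M'}^M\big(\rH_1(N',W)\big).$$
\end{lemma}

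\begin{proof}
The formula follows from the Mackey decomposition and Shapiro's lemma. The $N'$-socle filtration of $W$ is $P'$-stable, and $N'$ acts trivially on its graded pieces $W_j$. Each $\rH_1(N',W_j)=(N'/pN')\otimes W_j$ is finite-dimensional and smooth, so the same holds for $\rH_1(N',W)$ by Lemma \ref{smooth}.

For the nonvanishing, embed $W^*$ into $C^\infty(N',C)^{\oplus r}$ by a map which is bijective on $N'$-invariants. The cokernel is nonzero, so it has a nonzero invariant vector. This gives a nonzero element of $\rH^1(N',W^*)=\rH_1(N',W)^*$.
\end{proof}

In particular $\cC(X_\sigma,\tau)=\Hom_{M_0}(\rH_1(N_0,\sigma),\tau)$, since $G=PK$.

\subsection{Hecke action}
Throughout this subsection, $\tau$ is an irreducible admissible supersingular representation of $M$.

\begin{lemma}\label{nilp}
For $1\leq i\leq n-1$, the operator $U_i$ is nilpotent on $\cC(Y_i,\tau)$.
\end{lemma}

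\begin{proof}
There are two double cosets $Pg\cP_i$, according to whether or not the reduction of the line $Fg^{-1}e_n$ lies in $\langle e_1,\ldots,e_i\rangle$. They are represented by $w=1$ and by a permutation matrix $w$ for which $S:=w\{1,\ldots,i\}$ contains $n$. Accordingly, $Y_i|_P$ is the direct sum of two representations $\cind_{P'}^P(W)$, where $P'=P\cap w\cP_iw^{-1}=M'N'$ and $W$ is the $w$-conjugate of $\sigma^{N_{i,0}}$.

The summand with $n\in S$ is stable under $U_i$, because $wN_iw^{-1}\subset P$. For $u\in N_{i,0}$, we have $ut_i\in P\cP_i$ if and only if $u\in(N_{i,0}\cap P)\,t_iN_{i,0}t_i^{-1}$. Thus $U_i$ is triangular, and on each graded piece its powers are given by
$$U_i^m[1,v]=\sum_{u\in R_0/t^mR_0t^{-m}}[ut^m,v],\qquad t:=wt_iw^{-1},\quad R:=wN_iw^{-1}\cap P.$$
It suffices to treat each graded piece. Put $H:=\rH_1(N',W)$, and fix $c$ in the finite-dimensional space $\Hom_{M'}(H,\tau)=\Hom_M(\cind_{M'}^M(H),\tau)$.

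The group $R$ is abelian, and is the product of $R^M:=R\cap M$ and $R^N:=R\cap N$. The subgroup $R_0\subset P'$ acts trivially on $W$. The map
$$f_m:W\longrightarrow\cind_{P'}^P(W),\qquad v\longmapsto\sum_{u\in R^N_0/t^mR^N_0t^{-m}}[ut^m,v]$$
is $N'$-equivariant. Indeed, if $n\notin S$, then $R^N=1$, and conjugation by $t^{-m}$ maps $N'$ into itself without changing the action on $W$. If $n\in S$, then $N'$ is the product of $R_0^N$ and a group commuting with $t$. The induced map $f_{m*}$ on homology sends $H$ into $t^mH\subset\cind_{M'}^M(H)$. Since the restriction of $U_i^m$ to $W$ is the sum of the conjugates $uf_mu^{-1}$, we get
\begin{equation}\label{Um}
(U_i^mc)(x)=\sum_{u\in R_0^M/t^mR_0^Mt^{-m}}u\,c\big(f_{m*}(u^{-1}x)\big)\qquad(x\in H).
\end{equation}
We distinguish three cases.

\begin{enumerate}[$\bullet$]
\item Suppose $t$ is not central in $M$. Choose $s$ such that $t^sR_0^Mt^{-s}$ acts trivially on $H$, and let $m\geq s$. The map $f_m$ is invariant under conjugation by $t^mR_0^Mt^{-m}$. Hence $c(f_{m*}(u^{-1}x))=t^my_{u,m}$, where $y_{u,m}$ lies in the finite-dimensional space $c(H)\cap\tau^{R_0^M}$, which does not depend on $m$. If $\mathsf{U}$ denotes the operator in (F5), then \eqref{Um} becomes
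$$(U_i^mc)(x)=\sum_{u\in R_0^M/t^sR_0^Mt^{-s}}ut^s\,\mathsf{U}^{m-s}(y_{u,m}).$$
This vanishes for large $m$.
\item Suppose $S=\{1,\ldots,n-1\}$. Then $N'$ acts trivially on $W$, and $t^{-m}f_{m*}$ is the endomorphism of $H=(N'/pN')\otimes W$ given by multiplication by $\varpi^m$ on $N'$. It vanishes for large $m$.
\item Suppose $S=\{n\}$. Then $N'=N_0$ acts trivially on $W$, and $f_{m*}$ is induced by the transfer $N_0\to\varpi^mN_0$. This is multiplication by the index $q^{m(n-1)}$. Since $n\geq3$, the index lies in $p\varpi^m\fo$, so $f_{m*}=0$ for all $m\geq1$.\qedhere
\end{enumerate}
\end{proof}

\begin{propn}\label{ss}
The operators $T_1,\ldots,T_{n-1}$ are nilpotent on $\cC(X_\sigma,\tau)$.
\end{propn}

\begin{proof}
By Lemmas \ref{factor} and \ref{nilp}, $T_\nu$ acts by zero whenever $\nu_1-\nu_n$ is large enough.

Suppose $\dim(\sigma)>1$, and choose $j\notin\Sigma_\sigma$ with $1\leq j\leq n-1$. Let $i<n$. Every $\nu$ occurring in the expansion \eqref{satake} of $T_i^m$ satisfies $\nu_1+\cdots+\nu_j=m\min(i,j)$ and $\nu_1+\cdots+\nu_n=mi$. Thus
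$$\nu_1-\nu_n\geq m\big(\min(i,j)/j-i/n\big),$$
which tends to infinity with $m$. Hence $T_i^m$ acts by zero for large $m$.

Suppose now $\dim(\sigma)=1$. With the convention $T_0=1$, equation \eqref{satake} gives
$$T_{m\omega_i}=T_i^{m-2}(T_i^2-T_{i-1}T_{i+1})\qquad(m\geq2).$$
Let $(a_i)$ be a system of eigenvalues on $\cC(X_\sigma,\tau)$. If $a_i\neq0$ for some $i<n$, it follows that all $a_j$ are nonzero and that $a_j=a_1^j$. It therefore suffices to show $a_1=0$, and we know that any nonzero eigenvalue $a_1$ of $T_1$ satisfies $a_1^n=\omega_\tau(t_n)$, where $\omega_\tau$ is the central character.

The sum \eqref{Tnu} for $T_1$ is indexed by the hyperplanes of $k_F^n$. Those not containing $e_n$ contribute a multiple of the map $f_1$ from the last case of Lemma \ref{nilp}, which is zero on $H:=\rH_1(N_0,\sigma)$. Each of the others contributes an $N_0$-equivariant map sending $H$ into $gt_1H$ for some $g\in M_0$. Consequently, twisting $\tau$ by $\diag(g,x)\mapsto b^{\val(x)}$, with $b\in C^\times$, changes neither the space $\Hom_{M_0}(H,\tau)$ nor the operator $T_1$ on it. It multiplies $\omega_\tau(t_n)$ by $b$. Taking $b\neq1$ shows that $T_1$ has no nonzero eigenvalue.
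\end{proof}

\subsection{Relation to extensions}

\begin{defn}
An element $z\in C^\times$ is \emph{realized for the weight $\widetilde\sigma$} if there is an admissible representation $\Pi$ of $G$ over $C$, injective as a smooth representation of $K$, such that $x_z$ is an eigenvalue of $\cH$ on $\Hom_K(\widetilde\sigma,\Pi)$.
\end{defn}

Given $\sigma$, choose an irreducible $M_0$-quotient $\sigma'$ of $\rH_1(N_0,\sigma)$, which is possible by Lemma \ref{shapiro}. Let $\widetilde\sigma$ be the weight attached to $\sigma'$ by (F2).

\begin{propn}\label{extensions}
Suppose $z$ is realized for $\widetilde\sigma$. Then there exist an integer $r\geq1$, an admissible quotient $W$ of $X_\sigma/\fm^rX_\sigma$, a representation $\tau$ of $M$ on which $t_{n-1}$ acts by $z$, and a class in $\Ext^1_G(W,\ind_P^G(\tau))$ whose pullback to $X_\sigma$ is nonzero.
\end{propn}

\begin{proof}
By (F2) there is a nonzero map $\ind_P^G(V_z)\to\Pi$. Its image $\pi$ is admissible and finitely generated. By (F3), $\pi$ has a quotient $\ind_P^G(\tau)$ with $\tau$ irreducible, admissible and supersingular. By (F4), the composite
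\begin{equation}\label{composite}
\ind_P^G(V_z)\longrightarrow\pi\longrightarrow\ind_P^G(\tau)
\end{equation}
is induced by a surjection $V_z\to\tau$.

Let $c\in\cC(X_\sigma,V_z)$ be the map $\rH_1(N_0,\sigma)\to\sigma'\to V_z$. Its image $\bar c\in\cC(X_\sigma,\tau)$ is nonzero, since $\sigma'$ generates $V_z$. By (F1), $T_{n-1}-z$ kills $\Ext^2_{C[M]}((X_\sigma)_N,V_z)$. By \eqref{edge}, the element $(T_{n-1}-z)c$ therefore lifts to $\Ext^1_G(X_\sigma,\ind_P^G(V_z))$. On the other hand, $(T_{n-1}-z)\bar c\neq0$ by Proposition \ref{ss}. In view of \eqref{composite}, the second map in
$$\Hom_G(X_\sigma,\Pi/\pi)\longrightarrow\Ext^1_G(X_\sigma,\pi)\longrightarrow\cC(X_\sigma,\tau)$$
is nonzero. The first map is surjective, because $\Ext^1_G(X_\sigma,\Pi)=\Ext^1_K(\sigma,\Pi)=0$.

Both maps are $\cH$-linear. The source is finite-dimensional, and the target is killed by a power of $\fm$ by Proposition \ref{ss}. Hence some $\mathsf{f}:X_\sigma\to\Pi/\pi$ which is killed by a power of $\fm$ has nonzero image in $\cC(X_\sigma,\tau)$. We take $W:=\mathsf{f}(X_\sigma)$, with the class obtained from $0\to\pi\to\Pi\to\Pi/\pi\to0$.
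\end{proof}

\section{Automorphic forms of small slope}\label{global}

This section proves the following result.

\begin{thm}\label{realize}
Let $\widetilde\sigma$ be any weight.
\begin{enumerate}[(a)]
\item For $C=k$, infinitely many $z\in k^\times$ are realized for $\widetilde\sigma$.
\item For $C$ an algebraic closure of $k((y))$, some $z\notin k$ is realized for $\widetilde\sigma$.
\end{enumerate}
\end{thm}

Write $\chi=\chi_1\otimes\cdots\otimes\chi_n$ for $\widetilde\sigma^{I_1}$. Let $h$ be the element attached to $\widetilde\sigma$ by Lemma \ref{iwahori}, and let $d$ be the least total degree in $T_1,\ldots,T_{n-2}$ of a monomial of $h$. Put
$$\epsilon_0:=\frac{1}{4\max(d,n)},\qquad\psi:=\big[\chi_1\chi_{n-1}^{-1}\overline{\Nm}^{\,n-3}\big]:\fo^\times\longrightarrow\qpb^\times.$$

By Proposition \ref{weighttwo}, there are a cyclic extension $L^+/E^+$ of degree $n$ of totally real fields of even degree, a place $v$ of $E^+$ with $E^+_v=F$ which splits into $v_1,\ldots,v_n$, and a cuspidal representation $f$ of $\GL_2(\A_{L^+})$ with the following properties. It has parallel weight two and central character $\omega$ of finite order. For $j\geq2$, $f_{v_j}$ is an unramified twist of the Steinberg representation. Finally, $f_{v_1}$ is the normalized induction of tame characters $\mu^+,\mu^-$, with $\mu^+/\mu^-=\psi$ on $\fo^\times$ and
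$$0<\epsilon:=\val\big(q^{1/2}\mu^+(\varpi)\big)<\epsilon_0.$$

We will twice use Casselman's canonical lifting (\cite[Section 4.1]{Cas}). Let $\pi$ be an admissible representation of $\GL_m(F)$ in characteristic zero, and let $J$ be a compact open subgroup with an Iwahori factorization whose upper unipotent part is $U_0$. For dominant diagonal $t$ put $U_t:=\sum_{u\in U_0/tU_0t^{-1}}ut$. Then the part of $\pi^J$ on which the $U_t$ are invertible is isomorphic to the invariants of the diagonal part of $J$ in the normalized Jacquet module, and $U_t$ corresponds to $\delta_B^{-1/2}(t)\,t$. Here $\delta_B$ is the modulus character.

\subsection{Change of weight}
The next lemma is a form of the local constancy of slopes in $p$-adic families (compare \cite{Buz}). We include a direct proof.

\begin{lemma}\label{change}
There are an integer $a>n$ divisible by $q-1$ and a cuspidal representation $f'$ of $\GL_2(\A_{L^+})$ with central character $\omega$ such that:
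\begin{enumerate}[(a)]
\item $f'$ has weight $2a+2$ at the embeddings $L^+\to\qpb\cong\mathbb{C}$ above $v$, and weight $2$ at the others;
\item the normalized Jacquet module of $f'_{v_j}$ contains a tame character $\mu_j^+\otimes\mu_j^-$, with $\mu_1^+/\mu_1^-=\psi$ on $\fo^\times$;
\item the characters $\delta_j^\pm:=\Nm^{\pm a}|\cdot|^{\mp1/2}\mu_j^\pm$ satisfy $\val(\delta_1^\pm(\varpi))=\pm\epsilon$, and $\val(\delta_j^\pm(\varpi))=0$ for $j\geq2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $D$ be the totally definite quaternion algebra over $L^+$ split at all finite places, and let $\cO$ be the ring of integers of a large finite extension of $\qp$. Choose a level $K_D$ which is Iwahori at the $v_j$. Elsewhere we take it so small that $f$ has fixed vectors and that $D^\times/L^{+\times}$ acts freely on $(D\otimes\A_f)^\times/K_D\A_{L^+,f}^\times$. Let $m$ be the number of orbits. Let $\eta$ be the character of $K_D$ given by $\mu^+\otimes\mu^-$ at $v_1$.

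Let $W_a$ be the module of polynomials over $\cO$ in variables $z_{j,\kappa}$, indexed by $1\leq j\leq n$ and $\kappa:F\to\qpb$, of degree at most $2a$ in each variable. An integral matrix $g\in\GL_2(L^+_{v_j})$ with $g_{21}\in\fp$ and $g_{22}\in\fo^\times$ acts in each variable $z=z_{j,\kappa}$, through $\kappa$, by
$$(gQ)(z)=\left(\frac{(\varpi g_{12}z+g_{22})^2}{\varpi^{-\val(\det g)}\det g}\right)^aQ\left(\frac{g_{11}z+\varpi^{-1}g_{21}}{\varpi g_{12}z+g_{22}}\right).$$
Let $S_a\cong W_a^{\oplus m}$ be the module of functions $\Phi:D^\times\backslash(D\otimes\A_f)^\times\to W_a$ with central character $\omega$ and $\Phi(xg)=\eta(g)g^{-1}\Phi(x)$ for $g\in K_D$. It has commuting operators
$$(\mathsf{U}_j\Phi)(x):=\sum_{b\in\fo/\fp}g_b\Phi(xg_b),\qquad g_b:=\begin{pmatrix}\varpi&b\\0&1\end{pmatrix}\in\GL_2(L^+_{v_j}).$$
For $a>0$, the Jacquet--Langlands correspondence describes $S_a\otimes\qpb$ in terms of cuspidal representations satisfying (a), and $\mathsf{U}_j$ is $\Nm(\varpi)^a$ times the usual operator. Put
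$$e:=\lim_r(\mathsf{U}_2\cdots\mathsf{U}_n)^{r!},\qquad\mathsf{U}:=e\,\mathsf{U}_1\cdots\mathsf{U}_n.$$
By canonical lifting, and since $\delta_j^+\delta_j^-=\omega_{v_j}$, it suffices to show that $\mathsf{U}$ has an eigenvalue of valuation $\epsilon$.

The representation $f$ gives a primitive eigenvector in $S_0$, whose $\mathsf{U}_j$-eigenvalue has valuation $\epsilon$ for $j=1$ and $0$ for $j\geq2$. Take $a>n$ divisible by $q-1$ and by so high a power of $p$ that the matrices above fix the constant polynomials modulo $p^{m+2}$. We obtain a primitive $\Phi\in S_a$ with
\begin{equation}\label{approx}
\mathsf{U}\Phi\equiv\beta\Phi\pmod{p^{m+2}},\qquad\val(\beta)=\epsilon.
\end{equation}

Modulo $\varpi$, the matrix $g_b$ sets the variables $z_{j,\kappa}$ equal to zero. Hence $\mathsf{U}$ is congruent modulo $\varpi$ to an endomorphism of rank at most $m$. The $r\times r$ minors of $\beta^{-1}\mathsf{U}$ therefore have valuation at least $\max(r-m,0)-r\epsilon\geq-m\epsilon$. The same bound holds for the entries of the adjugate of $1-\beta^{-1}\mathsf{U}$.

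If $\mathsf{U}$ had no eigenvalue of valuation $\epsilon$, then $\det(1-\beta^{-1}\mathsf{U})$ would have valuation at most $0$. The entries of $(1-\beta^{-1}\mathsf{U})^{-1}$ would then have valuation at least $-m\epsilon$. By \eqref{approx}, the coordinates of $\Phi$ would have valuation at least $m+2-(m+1)\epsilon>0$, a contradiction.
\end{proof}

\subsection{Transfer to a unitary group}\label{transfer}

\subsubsection{}\label{theta} Choose an imaginary quadratic field $\cK\subset\qpb$ in which $p$ splits, and which ramifies at a prime where $L^+$ and $f'$ are unramified. Put $E:=E^+\cK$ and $L:=L^+\cK$. The base change $f'_L$ is cuspidal. The embedding of $\cK$ singles out places $w\mid v$ of $E$ and $w_j\mid v_j$ of $L$.

To each $\cK$-embedding $\kappa:L\to\qpb$ we attach an integer $b_\kappa$. If $\kappa$ induces $w_j$, we take $b_\kappa=b_j$, where
$$b_1=0,\qquad b_j=-j\quad(2\leq j\leq n-2),\qquad b_{n-1}=-2a-2,\qquad b_n=-6a-3.$$
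On the $n$ extensions of a $\cK$-embedding of $E$ not inducing $w$, we take the values $2,4,\ldots,2n$. Label the number $b_j\pm(a+\frac12)$ by $j^\pm$. In decreasing order, these $2n$ numbers are
\begin{equation}\label{order}
\underbrace{1^+,2^+,\ldots,(n-2)^+,\ 1^-,\ (n-1)^+}_{n\ \textnormal{terms}},\ 2^-,\ldots,(n-1)^-,\ n^+,\ n^-.
\end{equation}
The pair $1^\pm$, which has nonzero slope, thus occupies the positions of the highest root of $M$.

There is a Hecke character $\theta$ of $L$ with
$$\theta|_{\A_{L^+}^\times}=\omega^{-1},\qquad\theta_\infty(x)=\prod_\kappa\big(\kappa(x)/\overline{\kappa(x)}\big)^{b_\kappa},$$
and with arbitrary prescribed smooth restrictions to the groups $\cO_{L_{w_j}}^\times$. Indeed, these data define a character of $\A_{L^+}^\times L_\infty^\times\prod_j\cO_{L_{w_j}}^\times$. This group meets $L^\times$ in $L^{+\times}$ and has closed image in the idele class group, so the character extends.

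The characters $\widehat\theta_j:=\Nm^{b_j}\theta_{w_j}$ and $\varepsilon:=\Nm\,|\cdot|$ of $F^\times$ take values in units. Define a character $\delta=\delta_1\otimes\cdots\otimes\delta_{2n}$ of the diagonal torus of $\GL_{2n}(F)$ by
\begin{equation}\label{delta}
\delta_i:=\begin{cases}\varepsilon^{i-n}\,\widehat\theta_j\,\delta_j^+&\textnormal{if the $i$th term of \eqref{order} is }j^+,\\ \varepsilon^{i-n-1}\,\widehat\theta_j\,\delta_j^-&\textnormal{if it is }j^-.\end{cases}
\end{equation}
We embed $G$ in $\GL_{2n}(F)$ as the upper left block, and use the notation $t_i$ for $1\leq i\leq2n$. By Lemma \ref{change},
\begin{equation}\label{slopes}
\val(\delta(t_i))=\epsilon\quad(i\leq n-2),\qquad\val(\delta(t_i))=0\quad(i\geq n-1).
\end{equation}
On $\fo^\times$ we have $\delta_1/\delta_{n-1}=\Nm^{3-n+2a}\psi$. By the definition of $\psi$, we may therefore choose the $\theta_{w_j}$ tame and such that $\delta_i\equiv[\chi_i]\pmod\varpi$ on $\fo^\times$ for all $i\leq n$.

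\subsubsection{}\label{twist} Let $c\in(k^\times)^{n-1}$. By \cite[Lemma 4.1.1]{CHT}, finite order characters at finitely many places extend to a finite order Hecke character $\vartheta$. Multiplying $\theta$ by the quotient of a suitable $\vartheta$ by its complex conjugate under $\Gal(L/L^+)$, we can multiply $\theta_{w_j}(\varpi)$ by $[c_j]$ for all $j<n$, while keeping the properties above.

A monomial $\prod_{i\leq n}\delta_i(\varpi)^{r_i}$ has valuation $(r_1-r_{n-1})\epsilon$, and this operation multiplies it by
$$\big[c_1^{r_1+r_{n-1}}c_2^{r_2}\cdots c_{n-2}^{r_{n-2}}c_{n-1}^{r_n}\big].$$
Distinct monomials of equal valuation are thus multiplied by distinct characters of $c$. Hence, for $c$ in a nonempty Zariski open set, we have
\begin{equation}\label{hsmall}
\val\big(h(\delta(t_1),\ldots,\delta(t_n))\big)=d\epsilon\leq1/4,
\end{equation}
where the coefficients of $h$ are lifted by $[\,\cdot\,]$. The unit
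$$Z:=\delta(t_{n-1})^n\delta(t_n)^{1-n}$$
is multiplied by $[c_1^2c_2\cdots c_{n-2}c_{n-1}^{1-n}]$. So its reduction $\overline{Z}\in k^\times$ takes infinitely many values on that open set. We fix $\theta$ satisfying \eqref{hsmall}.

\subsubsection{} Let $\Sigma$ be a finite set of finite places of $E^+$ containing those above $p$ and those below a place where $L/E^+$, $f'$ or $\theta$ ramifies. Choose a totally positive element of $E^+$ which has the square class of the discriminant of $\cK$ at each place of $\Sigma$, and odd valuation at some other place. We adjoin its square root to all our fields, base change $f'$ and $\theta$, and keep the same notation, with $v$ now one of the two places above the old one. Nothing changes at $v$, and $f'_L$ remains cuspidal. Now $E/E^+$ is unramified at all finite places, and all our data are unramified above the inert places.

\subsubsection{} Consider the profinite group
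$$\Gamma:=\A_L^\times\Big/L^\times\A_{L^+}^\times L_\infty^\times\prod_{u\nmid v_n}\cO_{L_u}^\times.$$
The image of $\cO_{L_{w_n}}^\times$ has finite index in it. Let $\gamma\in\Gamma$ be the class of $\varpi_{w_1}^2\varpi_{w_2}\cdots\varpi_{w_{n-2}}\varpi_{w_{n-1}}^{1-n}$. If a positive power of $\gamma$ were trivial, we would obtain $x\in L^\times$ such that $x/\bar x$ equals $1$ in $L_{w_n}$ but has nonzero valuation at $w_1$, which is absurd. Hence there is a continuous homomorphism $\xi:\Gamma\to\Z_p$ with $\xi(\gamma)\neq0$.

Let $\zeta$ be a root of unity of $p$-power order. Replacing $\theta$ by $\theta\zeta^\xi$ in \eqref{delta} replaces $\delta$ by $\delta_\zeta:=\delta\zeta^{\xi'}$, where $\xi'$ is a $\Z_p$-valued homomorphism on the diagonal torus, independent of $\zeta$. It vanishes on the diagonal matrices of $K$, and
\begin{equation}\label{xi}
\xi'(t_{n-1}^nt_n^{1-n})=\xi(\gamma)\neq0.
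\end{equation}
Since $\zeta$ reduces to $1$, equations \eqref{slopes} and \eqref{hsmall} hold for $\delta_\zeta$ as well.

\subsubsection{} Let $\pi_\zeta$ be the automorphic induction of $f'_L\otimes\theta\zeta^\xi$ to $\GL_{2n}(\A_E)$ (\cite[Chapter 3]{AC}). It is conjugate self-dual by the condition on $\theta|_{\A_{L^+}^\times}$, and regular algebraic by the choice of the $b_\kappa$. It is cuspidal, because the $\Gal(L/E)$-conjugates of $f'_L\otimes\theta\zeta^\xi$ differ at infinity. It is unramified at inert places, and its conductor away from $v$ does not depend on $\zeta$. Its component at $w$ is the irreducible normalized induction of the unitary representations $f'_{v_j}\otimes(\theta\zeta^\xi)_{w_j}$.

Let $\bG/E^+$ be the unitary group of the standard hermitian form on $E^{2n}$. It is compact at infinity and has a reductive model over $\cO_{E^+}$. We use Labesse's descent theorem (\cite[Th\'eor\`emes 5.4 and 5.9]{Lab}; see also \cite[Section 1]{NT}). It says that a regular algebraic, conjugate self-dual, cuspidal representation which is unramified at inert places descends to an automorphic representation of $\bG$. The descent has the same components at split places, is spherical at inert places, and has the corresponding infinitesimal character.

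Let $\pi'_\zeta$ be the finite part of the descent of $\pi_\zeta$. Its infinite part is an algebraic representation $V\otimes V'$ independent of $\zeta$, where $V$ collects the embeddings above $v$. The highest weight of $V$, as a character of the torus of $\bG(E_v^+)=\GL_{2n}(F)$, is $\lambda=\bigotimes_i\Nm^{\lambda_i}$. Here $\lambda_i+n+\frac12-i$ is the $i$th term of \eqref{order}. In the usual way we obtain an equivariant embedding
\begin{equation}\label{embed}
\pi'_\zeta\otimes V\otimes V'\hookrightarrow C^0\big(\bG(E^+)\backslash\bG(\A_{E^+,f}),\qpb\big).
\end{equation}

Fix integral models $V^\circ$ and $V'^\circ$ of the algebraic representations. Choose a compact open subgroup $K^v$ away from $v$, \emph{independent of $\zeta$}, with three properties. Every $\pi'_\zeta$ has nonzero $K^v$-invariants; $K^v$ acts trivially on $V'^\circ/p$; and $\GL_{2n}(\fo)$ acts freely on
$$\mathcal{X}:=\bG(E^+)\backslash\bG(\A_{E^+,f})/K^v.$$

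\subsection{Reduction modulo $p$}
The representation $\cA:=C^\infty(\mathcal{X},k)$ of $\GL_{2n}(F)$ is admissible. Let $N''$ be the unipotent radical of the upper parabolic subgroup with Levi factor $G\times(F^\times)^n$, and put $\Delta:=1\times(\fo^\times)^n$. Let $\cB$ be the corresponding ordinary part of $\cA$. It is the direct summand of $\cA^{N''(\fo)}$ on which the locally finite Hecke operator of $t_nt_{n+1}\cdots t_{2n-1}$ is invertible, and it is an admissible representation of $G\times(F^\times)^n$ (\cite{Eme}).

Since $K\times\Delta$ acts freely on $\mathcal{X}/N''(\fo)$, the representation $\cA^{N''(\fo)}$ of $K\times\Delta$ is injective. Hence so is $\cB$, and
\begin{equation}\label{summand}
\cB|_{K\times\Delta}\textnormal{ is a direct summand of }C^\infty(K\times\Delta,k)^{\oplus r}\textnormal{ for some }r.
\end{equation}

Let $\cR$ be the quotient of the valuation ring of $\qpb$ by the ideal $\{\val\geq1/2\}$. It is a $k$-algebra via $[\,\cdot\,]$.

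\begin{lemma}\label{vector}
For each $\zeta$ there is an $(I,\chi)$-eigenvector $\bar\phi\in\cB\otimes_k\cR$ with zero annihilator in $\cR$, on which $\Delta$ acts by $\delta_\zeta$, and $U_i$ acts by $\delta_\zeta(t_i)$ for $1\leq i\leq n$.
\end{lemma}

\begin{proof}
Let $J\subset\GL_{2n}(\fo)$ be the group of matrices congruent modulo $\fp^s$ to an element of $I_1N''(\fo)$, where $s$ is large in terms of $\zeta$. In \eqref{order}, each $j^+$ precedes $j^-$. By the geometric lemma, the normalized Jacquet module of $\pi_{\zeta,w}$ therefore contains the product of the characters $\mu_j^\pm(\theta\zeta^\xi)_{w_j}$, taken in the order \eqref{order}. The first $n$ of these are tame.

By canonical lifting and \eqref{delta}, there is a nonzero vector $\mathsf{y}\in(\pi'_\zeta)^{JK^v}$ with $U_t\mathsf{y}=\delta_\zeta(t)\lambda(t)^{-1}\mathsf{y}$ for all dominant diagonal $t$. Let $v_\lambda$ generate the highest weight space of $V^\circ$. Choose $v'\in V'^\circ$ so that the function $\phi:=\mathsf{y}\otimes v_\lambda\otimes v'$ has maximal supremum norm under \eqref{embed}, and scale $\mathsf{y}$ so that $\|\phi\|=1$. Then $\phi$ is fixed by the integral upper unipotent matrices, and $U_t\phi=\delta_\zeta(t)\phi$.

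Let $\varrho$ be the supremum of the norm on $\mathsf{y}\otimes V^\circ\otimes V'^\circ$, and let $t:=t_1\cdots t_{2n-1}$. For $x\in V^\circ\otimes V'^\circ$ we have
$$\delta_\zeta(t)\,\mathsf{y}\otimes x=\sum_uut\big(\mathsf{y}\otimes\lambda(t)t^{-1}u^{-1}x\big).$$
Modulo $\varpi$, the operator $\lambda(t)t^{-1}$ is the projection of $V^\circ$ onto its highest weight space. Therefore $|\delta_\zeta(t)|\varrho\leq\max(1,|\varpi|\varrho)$. By \eqref{slopes}, $\val(\delta_\zeta(t))=(n-2)\epsilon<1/2$, so $\varrho\leq|\varpi|^{-1/2}$.

For $g\in I$, the vector $g\phi-[\chi(g)]\phi$ lies in $\varpi(\mathsf{y}\otimes V^\circ\otimes V'^\circ)$. The same holds for $g\phi-\phi$ when $g\in K^v$. These functions have norm at most $|\varpi|^{1/2}$. Hence $\phi$ reduces to an $(I,\chi)$-eigenvector $\bar\phi\in\cA\otimes\cR$. It takes a unit value, so its annihilator is zero. It lies in $\cB\otimes\cR$ because $\delta_\zeta(t_n\cdots t_{2n-1})$ is a unit.
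\end{proof}

\begin{proof}[Proof of Theorem \ref{realize}]
Take $\cH$ with coefficients in $k$, put $\Lambda:=k[[\Delta]]$, and let $\cM$ be the $k$-linear dual of $\Hom_K(\widetilde\sigma,\cB)$. This is a $\Lambda\otimes\cH$-module, finitely generated over $\Lambda$ by \eqref{summand}. Define $x:\Lambda\otimes\cH\to k[[y]]$ by
$$x(u):=\overline{\delta(u)}(1+y)^{\xi'(u)}\quad(u\in\Delta),\qquad x(T_i):=\overline{\delta(t_i)}(1+y)^{\xi'(t_i)}.$$

We claim that $x$ kills the annihilator of $\cM$. Let $g$ lie in this annihilator, and let $x^\zeta:\Lambda\otimes\cH\to\cR$ be given by $u\mapsto\delta_\zeta(u)$ and $T_i\mapsto\delta_\zeta(t_i)$. Apply Lemma \ref{iwahori} to the vector of Lemma \ref{vector}, inside the $\delta_\zeta$-eigenspace of $\Delta$. We obtain an $x^\zeta$-eigenvector in $\Hom_K(\widetilde\sigma,\cB)\otimes\cR$. By \eqref{hsmall}, its annihilator is contained in $\{\val\geq1/4\}$. Thus $\val(x^\zeta(g))\geq1/4$.

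The character $\delta$ takes values in a finite extension of $\qp$. So there is $0<\epsilon'\leq1/4$, independent of $\zeta$, such that $x^\zeta$ and $x|_{y=\zeta-1}$ agree modulo $\{\val\geq\epsilon'\}$. If $x(g)$ were $y^m$ times a unit, we would get $m\,\val(\zeta-1)\geq\epsilon'$ for all $\zeta\neq1$. This is impossible, which proves the claim.

Now let $k[[y]]\to C$ be either the reduction map to $k$, or the inclusion into an algebraic closure of $k((y))$. View $C$ as a $\Lambda$-module via $x$, and set
$$\Pi:=\varinjlim_J\Hom_\Lambda\big((\cB^J)^*,C\big),$$
where $J$ runs over the open subgroups of $K$. This is a smooth representation of $G$ over $C$. By \eqref{summand}, $\Pi|_K$ is a direct summand of $C^\infty(K,C)^{\oplus r}$, so it is admissible and injective. We have $\Hom_K(\widetilde\sigma,\Pi)=\Hom_\Lambda(\cM,C)$. By the claim and finite generation, $\cM\otimes_{\Lambda\otimes\cH,x}C\neq0$. Hence $x|_\cH$ is an eigenvalue on $\Hom_K(\widetilde\sigma,\Pi)$.

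By \eqref{slopes}, $x(T_i)=0$ for $i\leq n-2$ and $x(T_{n-1})\neq0$. After twisting $\Pi$ by an unramified character, the eigenvalue becomes $x_z$, where by \eqref{xi}
$$z^n=x(T_{n-1})^nx(T_n)^{1-n}=\overline{Z}\,(1+y)^{\xi(\gamma)}.$$
This power series is not constant, which proves (b). Setting $y=0$ and varying $\theta$ as in \ref{twist} proves (a).
\end{proof}

\section{Universal supersingular representations}\label{conclusion}

\begin{thm}\label{main}
Let $n\geq3$ and let $\sigma$ be any weight.
\begin{enumerate}[(a)]
\item The representation $\uss(\sigma)$ has an irreducible admissible quotient. This quotient is supersingular and contains $\sigma$.
\item It has infinitely many pairwise non-isomorphic irreducible admissible subquotients.
\item It is not admissible.
\end{enumerate}
\end{thm}

\begin{proof}
The formation of $\uss(\sigma)$ commutes with extension of scalars. Irreducible admissible representations over $k$ remain irreducible, and remain non-isomorphic, over $C$. So we may work over $k$. Let $\widetilde\sigma$ be as in Proposition \ref{extensions}. Note that each $\fm^jX_\sigma/\fm^{j+1}X_\sigma$ is a quotient of a finite direct sum of copies of $\uss(\sigma)$.

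(a) By Theorem \ref{realize}(a) and Proposition \ref{extensions}, some $X_\sigma/\fm^rX_\sigma$ has a nonzero admissible quotient $W$. Then $\Hom_G(X_\sigma,W)$ contains a nonzero element killed by $\fm$, that is, a nonzero map $\uss(\sigma)\to W$. Its image is admissible and finitely generated, so it has an irreducible admissible quotient. This quotient contains $\sigma$ with a supersingular eigenvalue, and is therefore supersingular (\cite{Her}).

(b) Let $z\in k^\times$ be realized for $\widetilde\sigma$, and take $W$ and a nonsplit extension of $W$ by $\ind_P^G(\tau)$ as in Proposition \ref{extensions}. By Zorn's lemma, there is a maximal pair consisting of a subrepresentation $W'\subset W$ and a splitting over $W'$. Then $W'\neq W$, and since $W/W'$ is artinian it has an irreducible subrepresentation $\rho$. The splitting does not extend to the preimage of $\rho$, so $\Ext^1_G(\rho,\ind_P^G(\tau))\neq0$.

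Thus $z\in\mathcal{Z}(\rho)$ for some irreducible admissible subquotient $\rho$ of $\uss(\sigma)$. There are infinitely many such $z$ by Theorem \ref{realize}(a), and each $\mathcal{Z}(\rho)$ is finite by Lemma \ref{finite}.

(c) Suppose $\uss(\sigma)$ is admissible. Then so is every $X_\sigma/\fm^rX_\sigma$. Let $C$ and $z\notin k$ be as in Theorem \ref{realize}(b). By Proposition \ref{extensions}, $z$ lies in $\mathcal{Z}((X_\sigma/\fm^rX_\sigma)\otimes_kC)$ for some $r$. This set is finite by Lemma \ref{finite}, and it is stable under $\mathrm{Aut}(C/k)$. But $z$ is transcendental over $k$, so its orbit is infinite. This is a contradiction.
\end{proof}

\begin{cor}\label{alleig}
For every $n\geq1$, every weight $\sigma$ and every character $x:\cH\to C$, we have $X_\sigma\otimes_{\cH,x}C\neq0$.
\end{cor}

\begin{proof}
The indices $i$ with $x(T_i)\neq0$ determine a lower parabolic subgroup with Levi factor $\prod_j\GL_{n_j}(F)$. By the partial Satake transform (\cite[Section 2.3]{Her}), the Jacquet module of $X_\sigma\otimes_{\cH,x}C$ is an outer tensor product of unramified twists of representations $\uss(\sigma_j)$ of the groups $\GL_{n_j}(F)$. Each factor is nonzero: trivially if $n_j=1$, by \cite{BL} if $n_j=2$, and by Theorem \ref{main} otherwise.
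\end{proof}

\appendix

\section{Construction of a weight two form}\label{app}

\begin{propn}\label{weighttwo}
Let $\psi$ be a tame character of $\fo^\times$ and let $\epsilon_0>0$. There exist a cyclic extension $L^+/E^+$ of degree $n$ of totally real fields of even degree, a place $v$ of $E^+$ with $E_v^+=F$ which splits into $v_1,\ldots,v_n$, and a cuspidal representation $f$ of $\GL_2(\A_{L^+})$ of parallel weight two with central character of finite order, such that:
\begin{enumerate}[(a)]
\item $f_{v_1}$ is the normalized induction of tame characters $\mu^+,\mu^-$, with $\mu^+/\mu^-=\psi$ on $\fo^\times$ and $0<\val(q^{1/2}\mu^+(\varpi))<\epsilon_0$;
\item $f_{v_j}$ is an unramified twist of the Steinberg representation for $j\geq2$.
\end{enumerate}
\end{propn}

We construct an abelian variety over $F$ from a filtered isocrystal with descent data, as in \cite{Vol}. We then globalize it on a twisted Hilbert modular variety, following the method of \cite{Tay}.

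\subsection{Preparation}

\subsubsection{} Choose a totally real field $E_0$ of even degree with a place $v$ of completion $F$, and a totally real cyclic extension $L_0/E_0$ of degree $n$ in which $v$ splits into $v_1,\ldots,v_n$. Let $F':=F(\varpi^{1/(q-1)})$. We view $\psi$ as a character of $\Gal(F'/F)$ by class field theory, normalized so that uniformizers correspond to arithmetic Frobenius elements. By \cite[Lemma 4.1.1]{CHT}, there is a character $\Psi:\Gal(\overline{L}_0/L_0)\to\mu_m$, for some $m$, which equals $\psi$ at $v_1$ and is trivial at $v_2,\ldots,v_n$ and at infinity. For $g\in\Gal(F'/F)$, choose $c(g)\in\mu_{2m}$ with $c(g)^2=\psi(g)$.

\subsubsection{} Let $s:=2\sin(2\pi/p^r)$. This is a totally real algebraic integer whose conjugates are smaller than $2\sqrt q$ in absolute value. All its $p$-adic valuations equal a number $\epsilon>0$ which tends to $0$ as $r\to\infty$. Fix $r$ with $\epsilon<\min(\epsilon_0,1/2)$. Let $\alpha\in\qpb$ be the root of $X^2-sX+q$ of valuation $\epsilon$. It is a Weil $q$-number with no real conjugates.

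Choose a CM field $\cE\subset\qpb$ which contains $\alpha$, $\mu_{2m}$ and an imaginary quadratic field $\cK$ in which $p$ splits, and which splits the division algebra attached to $\alpha$. Let $\cE^+$ be its maximal real subfield. By Honda--Tate theory (\cite{Tat}), there is an abelian variety $A_0/k_F$ of dimension $[\cE^+:\Q]$ with $\cE\subset\End(A_0)\otimes\Q$ and Frobenius $\alpha$. It has a polarization whose Rosati involution fixes $\cE^+$ (\cite[Lemma 9.2]{Kot}).

\begin{lemma}\label{lift}
There is an abelian variety $B/F'$ with an action of $\cO_{\cE^+}$ and with good reduction $\cE^+$-isogenous to $A_0$, together with $\cO_{\cE^+}$-linear isomorphisms $\phi_g:{}^gB\to B$, for $g\in\Gal(F'/F)$, which induce $c(g)$ on $A_0$.
\end{lemma}

\begin{proof}
The Dieudonn\'e isocrystal $\mathbb{D}$ of $A_0$ is free of rank one over $\cE\otimes W(k_F)$. As $p$ splits in $\cK$, we have $\mathbb{D}=\mathbb{D}_1\oplus\mathbb{D}_2$, where $\mathbb{D}_i$ is free over $\cE^+\otimes W(k_F)$ on one element $d_i$. The element $c(g)$ acts on the two summands by $c_1(g)$ and $c_1(g)^{-1}$, with $c_1(g)\in(\cE^+\otimes\qp)^\times$. By Hilbert's Theorem 90, there is $x\in(\cE^+\otimes F')^\times$ with $g(x)=c_1(g)^{-2}x$ for all $g$. Set
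$$\fil:=(\cE^+\otimes F')(d_1+xd_2)\subset\mathbb{D}\otimes F'.$$
Then $c(g)\fil=g(\fil)$. Moreover, $\fil$ is isotropic for the polarization, since the pairing is alternating and $\cE^+$ acts by self-adjoint operators.

Weak admissibility may be tested on $\cE^+$-stable subobjects, by uniqueness of the Harder--Narasimhan filtration, and separately at each $p$-adic place $u$ of $\cE^+$. The isocrystals $\mathbb{D}_{1,u}$ and $\mathbb{D}_{2,u}$ have distinct positive slopes with sum $1$. They are therefore the only nonzero proper $\cE^+$-stable subobjects of $\mathbb{D}_u$. Both meet $\fil$ trivially, so $(\mathbb{D},\fil)$ is weakly admissible.

By \cite{CF} and \cite[Corollary 2.2.6]{Ki2}, $(\mathbb{D},\fil)$ comes from a $p$-divisible group over $\cO_{F'}$. By the Serre--Tate theorem we obtain a formal lift of an abelian variety isogenous to $A_0$. Homomorphisms which respect the filtrations lift after multiplication by a power of $p$. In particular a multiple of the polarization lifts, so the formal lift is algebraic. Its generic fiber $B$ has an action of $\cE^+$ up to isogeny, and there are quasi-isogenies $\phi_g$ lifting $c(g)$. These satisfy
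\begin{equation}\label{cocycle}
\phi_g\circ{}^g\phi_{g'}=\frac{c(g)c(g')}{c(gg')}\,\phi_{gg'}=\pm\phi_{gg'}.
\end{equation}
The operators $\pm\phi_g\circ g$, for $g\in\Gal(\overline{F}/F)$, form a compact group acting $\cE^+$-linearly on the rational adelic Tate module. We replace $B$ by the isogenous variety given by a lattice stable under this group and under $\cO_{\cE^+}$.
\end{proof}

By \eqref{cocycle}, the maps $\phi_g\otimes c(g)$ form a descent datum on $B\otimes_{\cO_{\cE^+}}\cO_\cE$. Let $A_1/F$ be the resulting abelian variety with $\cO_\cE$-action. For $\ell\neq p$ we have $V_\ell(A_1)=V_\ell(A_0)\otimes_{\cE^+}\cE$. An inertia element $g$ acts on this space by $c(g)\otimes c(g)$, and the arithmetic Frobenius of $F'$ acts by $\alpha\otimes1$. Hence, for each place $\mathfrak{l}\mid\ell$ of $\cE$,
\begin{equation}\label{local}
V_{\mathfrak{l}}(A_1)\cong\psi\,\mathrm{nr}_\alpha\oplus\mathrm{nr}_{\bar\alpha},
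\end{equation}
where $\mathrm{nr}_\alpha$ is the unramified character sending arithmetic Frobenius to $\alpha$.

Let $\mathfrak{c}$ be the polarization module of $B_{\overline{F}}$, an invertible $\cO_{\cE^+}$-module with a notion of positivity. The group $\Gal(\overline{F}/F)$ acts on $\mathfrak{c}$ by means of the $\phi_g$. It acts through a finite group of totally positive units, hence trivially.

\subsection{Proof of Proposition \ref{weighttwo}}

\subsubsection{} The moduli stack over $\Q$ of $\mathfrak{c}$-polarized Hilbert--Blumenthal abelian varieties is smooth and geometrically connected (\cite{Rap}). Let $Y$ classify such a variety $B'$ together with a generator $\mathsf{e}$ of the rank one module $\mathrm{Lie}(B')\otimes_{\cE^+}\cE$. It is a torsor over that stack under $\mathrm{Res}_{\cE/\Q}\mathbb{G}_m$, and its objects have no automorphisms. So $Y$ is a smooth, geometrically connected, quasi-projective variety.

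Let $\mathsf{A}\to Y$ be the abelian scheme with fibers $B'\otimes_{\cO_{\cE^+}}\cO_\cE$. An element $c\in\mu_{2m}\subset\cO_\cE^\times$ acts on $\mathsf{A}\to Y$ by $(B',\mathsf{e},x)\mapsto(B',c\mathsf{e},cx)$. The automorphism $-1$ of $B'$ shows that this action depends only on $c^2\in\mu_m$. We may therefore twist by $\Psi$, letting $g$ act on geometric points by $\Psi(g)\circ g$. We obtain $\mathsf{A}^\Psi\to Y^\Psi$ over $L_0$. The Weil pairing shows that the two-dimensional representations $V_{\mathfrak{l}}$ of its fibers have determinant $\Psi$ times the cyclotomic character.

The variety $Y^\Psi$ has the following local points.
\begin{enumerate}[$\bullet$]
\item At $v_1$, take $B$ together with a generator of $\mathrm{Lie}(A_1)$. Since the $\phi_g$ respect the $\mathfrak{c}$-polarization, this is an $F$-point of $Y^\Psi$. Its fiber is $A_1$.
\item At $v_j$ with $j\geq2$, and at the real places, the twist is trivial. Take a $\mathfrak{c}$-polarized Tate variety, with periods in the local field. At $v_j$ it has split toric reduction.
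\end{enumerate}
Fix a prime $\ell\neq p$ split completely in $\cE$, and a place $\mathfrak{l}\mid\ell$. By \cite{Ki1}, the local Galois representation on the stalks of a lisse $\ell$-adic sheaf is locally constant for the $p$-adic topology. So $V_{\mathfrak{l}}$ is constant on a neighborhood $\Omega_j$ of our point at $v_j$.

We apply Moret-Bailly's theorem (\cite{MB}, \cite[Proposition 3.1.1]{BLGGT}) to $\mathrm{Res}_{L_0/E_0}Y^\Psi$. It gives a totally real Galois extension $E_1/E_0$, linearly disjoint from $L_0$ and split at $v$, and an $E_1$-point which lies in $\prod_j\Omega_j$ at each place above $v$. We fix one such place and again call it $v$. We obtain an abelian variety $A$ over $L_1:=L_0E_1$ such that $V_{\mathfrak{l}}(A)$ is given by \eqref{local} at $v_1$, and is the representation of a Tate variety at $v_2,\ldots,v_n$.

\subsubsection{} The Tate modules of $A$ form a compatible system of rank two. It is regular, since $\mathrm{Lie}(A)$ is free of rank one over $\cE\otimes L_1$. It is totally odd, since $\Psi$ is trivial at infinity. Its members are semisimple by Faltings' theorem. At places of $\cE$ not above $p$, inertia at $v_2$ acts through nontrivial unipotent elements, because $A$ has toric reduction there. These members are therefore absolutely irreducible on every open subgroup.

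We need modularity over a field which is still cyclic of degree $n$ over a subfield. As in \ref{theta}, choose an algebraic character $\vartheta$ over $L_1\cK$ whose product with its conjugate is $\Psi^{-1}$, and whose Hodge--Tate weights are far apart. Consider the compatible system induced from $V_{\mathfrak{l}}(A)\otimes\vartheta$ to $E_1\cK$. It is regular, and irreducible by Mackey's criterion. It is polarized and totally odd: if $\mathsf{c}$ is a complex conjugation, the pairing $\det(x,\mathsf{c}y)$ on $V_{\mathfrak{l}}(A)$ is symmetric, and this property is preserved by twisting and induction.

By \cite[Theorem 5.4.1]{BLGGT}, such a system becomes automorphic over a CM extension $E_2\cK$ of $E_1\cK$, linearly disjoint from $L_1\cK$, with $E_2/E_1$ totally real and Galois. Automorphy of an irreducible solvable induction implies automorphy of the inducing representation (\cite[Lemma 2.2.4]{BLGGT}). After untwisting, $V_{\mathfrak{l}}(A)$ is thus automorphic over $L_1E_2\cK$.

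Let $E^+\subset E_2$ be the fixed field of a decomposition group above $v$, and put $L^+:=L_1E^+$. Then $E^+$ has a place above $v$ with completion $F$, and this place splits in the cyclic extension $L^+/E^+$ of degree $n$. The extension $L_1E_2\cK/L^+$ is solvable. By solvable descent (\cite[Lemma 2.2.2]{BLGGT}), $V_{\mathfrak{l}}(A)$ comes from a cuspidal representation $f$ of $\GL_2(\A_{L^+})$ of parallel weight two, which we normalize to be unitary.

Local-global compatibility at places not dividing $\ell$ gives (b). By \eqref{local}, it also shows that $\mu^+|_{\fo^\times}=\psi$, that $\mu^-$ is unramified, and that $q^{1/2}\mu^+(\varpi)$ is $\alpha$ times a root of unity. This gives (a).\qed

\begin{thebibliography}{BLGGT}

\bibitem[AHHV]{AHHV} N. Abe, G. Henniart, F. Herzig, M.-F. Vign\'eras, \emph{A classification of irreducible admissible mod $p$ representations of $p$-adic reductive groups}, J. Amer. Math. Soc. 30 (2017).

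\bibitem[AHHV2]{Q} N. Abe, G. Henniart, F. Herzig, M.-F. Vign\'eras, \emph{Questions on mod $p$ representations of reductive $p$-adic groups}, arXiv:1703.02063.

\bibitem[AHV]{AHV} N. Abe, G. Henniart, M.-F. Vign\'eras, \emph{Modulo $p$ representations of reductive $p$-adic groups: functorial properties}, Trans. Amer. Math. Soc. 371 (2019).

\bibitem[AC]{AC} J. Arthur, L. Clozel, \emph{Simple algebras, base change, and the advanced theory of the trace formula}, Ann. of Math. Studies 120, 1989.

\bibitem[BLGGT]{BLGGT} T. Barnet-Lamb, T. Gee, D. Geraghty, R. Taylor, \emph{Potential automorphy and change of weight}, Ann. of Math. 179 (2014).

\bibitem[BL]{BL} L. Barthel, R. Livn\'e, \emph{Irreducible modular representations of $\GL_2$ of a local field}, Duke Math. J. 75 (1994).

\bibitem[BO]{BO} J. Bella\"iche, A. Otwinowska, \emph{Platitude du module universel pour $\GL_3$ en caract\'eristique non banale}, Bull. Soc. Math. France 131 (2003).

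\bibitem[BP]{BP} J. Bergdall, R. Pollack, \emph{A remark on non-integral $p$-adic slopes for modular forms}, C. R. Math. Acad. Sci. Paris 355 (2017).

\bibitem[Bre]{Bre} C. Breuil, \emph{Sur quelques repr\'esentations modulaires et $p$-adiques de $\GL_2(\qp)$, I}, Compositio Math. 138 (2003).

\bibitem[Buz]{Buz} K. Buzzard, \emph{Eigenvarieties}, in $L$-functions and Galois representations, LMS Lecture Note Ser. 320, 2007.

\bibitem[BG]{BG} K. Buzzard, T. Gee, \emph{Explicit reduction modulo $p$ of certain two-dimensional crystalline representations}, Int. Math. Res. Not. (2009).

\bibitem[Cas]{Cas} W. Casselman, \emph{Introduction to the theory of admissible representations of $p$-adic reductive groups}, notes, 1995.

\bibitem[CHT]{CHT} L. Clozel, M. Harris, R. Taylor, \emph{Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations}, Publ. Math. IH\'ES 108 (2008).

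\bibitem[CF]{CF} P. Colmez, J.-M. Fontaine, \emph{Construction des repr\'esentations $p$-adiques semi-stables}, Invent. Math. 140 (2000).

\bibitem[Eme]{Eme} M. Emerton, \emph{Ordinary parts of admissible representations of $p$-adic reductive groups I, II}, Ast\'erisque 331 (2010).

\bibitem[FLLMR]{FLLMR} Z. Feng, H. Lee, R. Li, V. McDonald, N. Reddy, \emph{Non-admissibility of some universal supersingular representations}, arXiv:2605.17836.

\bibitem[GK]{GK} E. Gro\ss e-Kl\"onne, \emph{On the universal module of $p$-adic spherical Hecke algebras}, Amer. J. Math. 136 (2014).

\bibitem[Hau]{Hau} J. Hauseux, \emph{Parabolic induction and extensions}, Algebra Number Theory 12 (2018).

\bibitem[Her]{Her} F. Herzig, \emph{The classification of irreducible admissible mod $p$ representations of a $p$-adic $\GL_n$}, Invent. Math. 186 (2011).

\bibitem[HKV]{HKV} F. Herzig, K. Kozio\l, M.-F. Vign\'eras, \emph{On the existence of admissible supersingular representations of $p$-adic reductive groups}, Forum Math. Sigma 8 (2020).

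\bibitem[Hey]{Hey} C. Heyer, \emph{The left adjoint of derived parabolic induction}, Math. Z. 305 (2023).

\bibitem[Ki1]{Ki1} M. Kisin, \emph{Local constancy in $p$-adic families of Galois representations}, Math. Z. 230 (1999).

\bibitem[Ki2]{Ki2} M. Kisin, \emph{Crystalline representations and $F$-crystals}, in Algebraic geometry and number theory, Progr. Math. 253, 2006.

\bibitem[Kot]{Kot} R. Kottwitz, \emph{Points on some Shimura varieties over finite fields}, J. Amer. Math. Soc. 5 (1992).

\bibitem[Koz]{Koz} K. Kozio\l, \emph{The first pro-$p$-Iwahori cohomology of mod-$p$ principal series for $p$-adic $\GL_n$}, Trans. Amer. Math. Soc. 372 (2019).

\bibitem[Lab]{Lab} J.-P. Labesse, \emph{Changement de base CM et s\'eries discr\`etes}, in On the stabilization of the trace formula, Int. Press, 2011.

\bibitem[MB]{MB} L. Moret-Bailly, \emph{Groupes de Picard et probl\`emes de Skolem II}, Ann. Sci. \'Ecole Norm. Sup. 22 (1989).

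\bibitem[NT]{NT} J. Newton, J. Thorne, \emph{Symmetric power functoriality for holomorphic modular forms}, Publ. Math. IH\'ES 134 (2021).

\bibitem[Rap]{Rap} M. Rapoport, \emph{Compactifications de l'espace de modules de Hilbert--Blumenthal}, Compositio Math. 36 (1978).

\bibitem[Tat]{Tat} J. Tate, \emph{Classes d'isog\'enie des vari\'et\'es ab\'eliennes sur un corps fini}, S\'eminaire Bourbaki, exp. 352 (1968).

\bibitem[Tay]{Tay} R. Taylor, \emph{Remarks on a conjecture of Fontaine and Mazur}, J. Inst. Math. Jussieu 1 (2002).

\bibitem[Vig]{Vig} M.-F. Vign\'eras, \emph{The right adjoint of the parabolic induction}, in Arbeitstagung Bonn 2013, Progr. Math. 319, 2016.

\bibitem[Vol]{Vol} M. Volkov, \emph{A class of $p$-adic Galois representations arising from abelian varieties over $\qp$}, Math. Ann. 331 (2005).

\bibitem[Wu]{Wu} Z. Wu, \emph{A note on presentations of supersingular representations of $\GL_2(F)$}, Manuscripta Math. 165 (2021).

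\end{thebibliography}

\end{document}
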